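# Bouncing-ball eigenfunctions in almost every Bunimovich stadium and Sinai billiard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for almost every Bunimovich stadium, individual Dirichlet eigenfunctions are asymptotic in $L^2$ to the separated modes of the central rectangle. For each horizontal quantum number this holds for a density-one set of vertical quantum numbers, with a polynomial rate. At least $E^{5/8-o(1)}$ such eigenfunctions lie below energy $E$. Bouncing-ball sequences exist for all lengths outside a set of dimension at most $8/9$. Analogous results hold for Sinai billiards.

## 1. Introduction

The Bunimovich stadium is $S_t=\{|y|<1,\ |x|<t+\sqrt{1-y^2}\}$. The normalized modes of its rectangle $\{|x|<t\}$, extended by zero, and their energies are

$$q_{m,n}=t^{-1/2}\sin\frac{n\pi(x+t)}{2t}\,\sin\frac{m\pi(y+1)}2\,\mathbf 1_{|x|<t},\qquad E_{m,n}=\frac{\pi^2}4\Big(m^2+\frac{n^2}{t^2}\Big).$$

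Computations and experiments show eigenfunctions resembling $q_{m,n}$. O'Connor and Heller [OH] argued that these *bouncing-ball modes* persist at arbitrarily high energy.

### Previous results

- Building on [OH] and Zelditch [Ze], Hassell [Has] proved that for almost every $t\in[1,2]$ some semiclassical measure gives positive mass to the bouncing-ball orbits. So quantum unique ergodicity (QUE) fails for these $t$.
- Li and Liu [LL] and Han [Han] deduced non-equidistribution in physical space. Han notes that scarring on the rectangle itself was unknown, even for almost every $t$.
- Li and Zworski [LZ] stretched the caps into half-ellipses. For almost every stretching factor they found $o(1)$ quasimodes close to rectangle modes, and eigenfunctions concentrating on the bouncing-ball orbits. Their theorem does not cover circular caps, does not show that any eigenfunction is close to a rectangle mode, and gives no rate or count. They name the Bunimovich and Sinai billiards as their original goal.

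Lower bounds on the mass in or near the caps are proved in [BZ, BHW].

### New results

All eigenfunctions are $L^2$-normalized Dirichlet eigenfunctions.

**Theorem 1 (stadium).** *Let $\delta_m=m^{-1/4}$.*

*(a) For almost every $t>0$ and every $n$, there is a density-one set of $m$ for which $S_t$ has an eigenfunction $\varphi_{m,n}$, with eigenvalue $\lambda_{m,n}$, such that*

$$\|\varphi_{m,n}-q_{m,n}\|_{L^2}\le n\delta_m\log^2m,\qquad |\lambda_{m,n}-E_{m,n}|\le n^2\delta_m^2\log^2m.\tag{1.1}$$

*(b) For almost every $t$, (1.1) holds for a proportion $1-o(1)$, as $M\to\infty$, of the pairs with $2\le m\le M$ and $n\le(\delta_m\log^3m)^{-1}$. Hence, for large $E$, at least $cE^{5/8}/\log^3E$ of these eigenfunctions have eigenvalue below $E$.*

*(c) For every $t$ outside a meagre set of packing dimension, hence Hausdorff dimension, at most $8/9$, there is a sequence $m_j\to\infty$ with the following property. For every $n$ there are eigenfunctions with $\|\varphi_{m_j,n}-q_{m_j,n}\|\to0$ and $\lambda_{m_j,n}-E_{m_j,n}\to0$.*

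In particular, the mass of these eigenfunctions in the rectangle tends to one. Part (c) also shows that the set of stadia satisfying QUE has dimension at most $8/9$.

Fix $0<r<1$. The Sinai billiard is $\Sigma_t=\big((-t-r,t+r)\times(-1,1)\big)\setminus\overline{B(0,r)}$. For this domain $m$ and $n$ are always even, $E_{m,n}$ is as above, and

$$q_{m,n}=t^{-1/2}\operatorname{sgn}(x)\sin\frac{n\pi(|x|-r)}{2t}\,\sin\frac{m\pi y}2\,\mathbf 1_{|x|>r}.$$

**Theorem 2 (Sinai billiard).** *Theorem 1 holds for $\Sigma_t$ with $\delta_m=m^{-1/8}(\log m)^{1/2}$, with count $cE^{9/16}/\log^{7/2}E$, and with dimension bound $16/17$.*

Both theorems follow from an estimate for a single mode. Put

$$(\beta,\tau)=(m^{-1/2},1)\ \text{ for }S_t,\qquad(\beta,\tau)=(m^{-1/4},\log m)\ \text{ for }\Sigma_t,$$

so that $\delta_m=\sqrt{\beta\tau}$.

**Theorem 3.** *Let $\mathcal T=[t_-,t_+]\subset(0,\infty)$. There are $C,m_0$ such that the following holds for $m\ge m_0$, all $n$, and $0<\varepsilon\le1$. For all $t\in\mathcal T$ outside a set of measure at most $Cn\delta_m/\varepsilon$, there is an eigenpair $(\varphi,\lambda)$ with*

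$$\|\varphi-q_{m,n}\|\le\varepsilon,\qquad|\lambda-E_{m,n}|\le\varepsilon n\delta_m.$$

*Within the symmetry class of $q_{m,n}$, the eigenvalue $\lambda$ is simple and at distance at least $n\delta_m/(8\varepsilon\tau)$ from the rest of the spectrum.*

The case of every $t$ remains open. We also prove no upper bound on the number of modes. The exponent predicted for the stadium is $3/4$ [BSS, Ta, LBK], which we do not reach.

### Method

We regard the cap as a scatterer at the end of a waveguide, at an energy near the threshold of the $m$-th channel. The main step, Proposition 4, shows that the cap has no approximate threshold resonance. It uses no averaging. We then average over $t$, which enters only through diagonal phases multiplying the scattering matrix. For most $t$, the $m$-th channel is weakly coupled to the rest of the billiard, and the rest has no eigenvalue near $E_{m,n}$.

Varying the length comes from [Has]. The interface source and the use of harmonic measure come from [LZ]. We also use the scattering approach to billiard spectra [DS], Rellich identities as in [BHW, CD], and Wegner and weak-$L^1$ estimates in the spirit of [We, AENSS].

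## 2. The wing as a scatterer

Throughout, $m$ is large. Implicit constants depend only on $\mathcal T$ and $r$.

By symmetry we work on a quarter domain $\Omega_t$. It consists of the rectangle $(-t,0)\times(0,1)$, the interface $\Gamma=\{0\}\times(0,1)$, and the wing

$$W=\{x,y>0,\ x^2+y^2<1\}\quad\text{or}\quad W=\big((0,r)\times(0,1)\big)\setminus\overline{B((r,1),r)}.$$

The boundary condition is Neumann on $y=0$ if $m$ is odd, Neumann on $x=-t$ if $n$ is odd, and Dirichlet otherwise. Let $H_t$ be this Laplacian.

Let $\gamma$ be the part of $\partial W$ outside $\Gamma\cup\{y=0\}$, and let $\nu$ be the outward normal. In both geometries $\nu_x,\nu_y\ge0$ on $\gamma$.

Channel indices $l$ run over the positive integers with the parity of $m$. Put $\eta_l=l\pi/2$ and $e_l(y)=\sqrt2\sin(\eta_l(1-y))$. These form an orthonormal basis of $L^2(0,1)$. We consider energies

$$E=k^2\in I_m:=[\eta_m^2-m^{2/3},\ \eta_m^2+m^{2/3}],$$

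so $k=\eta_m+o(1)$. Set $\omega_l=|E-\eta_l^2|^{1/2}$ for $l\ne m$, and $\omega_m=\sqrt k$. Then

$$\omega_l^2\asymp(1+|l-m|)(l+m),\qquad\sum_{l<m}\omega_l^{-1}\lesssim1.\tag{2.1}$$

Channels $l<m$ are *open*, and channels $l>m$ are *closed*.

Let $\Omega_\infty$ be the domain with a half-infinite rectangle. Consider solutions of $(\Delta+E)u=0$ in $\Omega_\infty$ that satisfy the boundary conditions and are $H^1$ on bounded sets. For $x<0$ write $u=\sum u_l(x)e_l(y)$, and put

$$f=u|_\Gamma=\sum f_le_l,\qquad d=u_x|_\Gamma=\sum d_le_l,\qquad\psi=-\partial_\nu u|_\gamma .$$

Let $\mathcal N_E$ be the space of such solutions whose closed channels decay. Thus $u_l=f_le^{\omega_lx}$ and $d_l=\omega_lf_l$ for $l>m$.

After reflection in the straight sides at the corners, the boundary is locally $C^{1,1}$. So these solutions are locally $W^{2,p}$ up to the boundary for all $p<\infty$. This justifies the integrations by parts below.

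Define quadratic forms on $\mathcal N_E$ by

$$\mathcal F=\sum_{l<m}\omega_l|f_l|^2+\sum_{l\le m}\omega_l^{-1}|d_l|^2,\qquad\mathcal G=\sum_{l\ge m}\omega_l|f_l|^2,\qquad\mathcal M=\mathcal F+\mathcal G,$$

$$\mathcal Q=\|u\|_{L^2(W)}^2+\sum_{l>m}\omega_l^{-1}|f_l|^2 .$$

**Proposition 4.** *For large $m$ and all $E\in I_m$, the form $\mathcal F$ is positive definite on $\mathcal N_E$. Moreover:*

*(i) $|f_m|^2\lesssim\beta\,\mathcal F(u)$ for all $u\in\mathcal N_E$.*

*(ii) $\sum_j\mathcal Q(u^j)\lesssim\tau$ for every $\mathcal F$-orthonormal family $(u^j)$ in $\mathcal N_E$.*

The proof occupies §§2–4. There, norms of $u$ and its derivatives are taken in $L^2(W)$. We begin with identities valid in both geometries.

### 2.1. Rellich identities

Put $L=|\nabla u|^2-E|u|^2$. Green's formula gives

$$\int_WL=-\sum_ld_l\bar f_l=O(\mathcal M).\tag{2.2}$$

For a real vector field $Z$, Rellich's identity is

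$$\int_W\Big(2\operatorname{Re}\sum_{a,b}\partial_aZ_b\,\partial_au\,\partial_b\bar u-L\operatorname{div}Z\Big)=\int_{\partial W}\Big(2\operatorname{Re}(Z\bar u\,\partial_\nu u)-L\,Z\cdot\nu\Big).$$

Take $Z=\partial_x,\ x\partial_x,\ x^2y\partial_y,\ y\partial_y$ in turn, and use $\int_Wx^2L=\|u\|^2$. The side $y=0$ contributes nothing, and we obtain

$$\int_\gamma\nu_x|\psi|^2=\sum_{l\le m}\big(|d_l|^2+(E-\eta_l^2)|f_l|^2\big)\le k\mathcal F+k|f_m|^2,\tag{R1}$$

$$\int_\gamma x\nu_x|\psi|^2=2\|u_x\|^2+O(\mathcal M),\tag{R2}$$

$$\int_\gamma x^2y\nu_y|\psi|^2=2\|xu_y\|^2+4\operatorname{Re}\langle yu_x,xu_y\rangle-\|u\|^2,\tag{R3}$$

$$\int_\gamma y\nu_y|\psi|^2=2\|u_y\|^2+2\operatorname{Re}\int_0^1y\,\overline{f'(y)}\,d(y)\,dy+O(\mathcal M).\tag{R4}$$

In (R1) the closed channels cancel term by term. We also have $\|u\|\le\|u_x\|$, because each horizontal segment of $W$ has length at most one and ends on $\gamma$.

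### 2.2. Testing against separated solutions

Green's formula with $e^{-\omega_lx}e_l(y)$ gives

$$2\omega_lf_l=-\int_\gamma\psi\,e^{-\omega_lx}e_l(y)\,ds\qquad(l>m).\tag{2.3}$$

Next let $\eta=\eta_m+O(1)$ be real, and let $\xi^2+\eta^2=E$. Then $\xi=O(\sqrt k)$ is real or imaginary. The function $Y_\eta(y)=\sin(\eta_m-\eta y)$ satisfies the boundary condition at $y=0$, and

$$s_l:=\int_0^1e_lY_\eta\,dy=\frac{\sqrt2\,\eta_l\sin(\eta_m-\eta)}{\eta_l^2-\eta^2}=O\Big(\frac1{1+|l-m|}\Big).$$

Green's formula gives $\int_\gamma\psi e^{-i\xi x}Y_\eta\,ds=-\sum_l(d_l+i\xi f_l)s_l$. Since $\sum_{l\le m}\omega_ls_l^2\lesssim\sqrt k$, Cauchy–Schwarz yields

$$\int_\gamma\psi\,e^{-i\xi x}Y_\eta\,ds=-i\xi f_ms_m-\sum_{l>m}(\omega_l+i\xi)f_ls_l+O(k^{1/4}\mathcal F^{1/2}).\tag{2.4}$$

### 2.3. The Fourier transform

Extend $u|_W$ across $y=0$ by parity, and then by zero, to a function $v$ on $\mathbb R^2$. Extend $f,d,\psi$ in the same way. Write $\hat v(\zeta)=\int v(z)e^{-iz\cdot\zeta}dz$, where $\zeta=(\xi,\eta)\in\mathbb R^2$. Green's formula gives

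$$(k^2-|\zeta|^2)\hat v=\widehat{\psi\,ds}+\mathcal C,\qquad\mathcal C(\zeta)=\hat d(\eta)+i\xi\hat f(\eta).\tag{2.5}$$

Let $d\mu=((|\zeta|^2-k^2)^2+k^2)^{-1}d\zeta$. This measure has total mass $O(1/k)$. Every $w\in L^2$ supported in $[-1,1]^2$ satisfies

$$\|w\|^2\lesssim\int\big|(k^2-|\zeta|^2)\hat w\big|^2d\mu.\tag{2.6}$$

To see this, split a circle into four graphs of slope at most one. Cauchy–Schwarz in one variable and Plancherel in the other give $\int_{|\zeta|=\rho}|\hat w|^2ds\lesssim\|w\|^2$. So, for small $c$, the annulus $||\zeta|-k|\le c$ carries at most half the mass of $\hat w$. Outside it, $||\zeta|^2-k^2|\ge ck$. This proves (2.6).

Finally, put

$$N(\eta)=1+\big||\eta|-k\big|,\qquad\varpi(\eta)=\sqrt{k\min(k,N(\eta))}.$$

With $a=k^2-\eta^2$, residue calculus gives

$$\begin{aligned}\int\frac{d\xi}{(\xi^2-a)^2+k^2}&=\frac\pi k\operatorname{Re}\,(a+ik)^{-1/2}\lesssim\frac1{k\varpi(\eta)},\\ \int\frac{\xi^2\,d\xi}{(\xi^2-a)^2+k^2}&=\frac\pi k\operatorname{Re}\,(a+ik)^{1/2}\lesssim\frac{\varpi(\eta)}k.\end{aligned}\tag{2.7}$$

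## 3. Proof of Proposition 4 for the stadium

We first bound the solution in the cap by its full Cauchy data $\mathcal M$. We then show that $\mathcal G\lesssim\mathcal F$.

Here $\nu=(x,y)$ on $\gamma$. By (R1)–(R3),

$$\int_\gamma x|\psi|^2+\|u_x\|^2+\|xu_y\|^2\lesssim k\mathcal M.\tag{3.1}$$

On $\gamma$ we have $|e_l(y)|\lesssim l(1-y)\le lx^2$, and $x$ is comparable to arc length from $(0,1)$. So (2.3) gives, for $l>m$,

$$|f_l|\lesssim l\,\omega_l^{-3}\|x^{1/2}\psi\|_{L^2(\gamma)},\qquad|f_l|\lesssim l\,\omega_l^{-7/2}\|\psi\|_{L^2(\gamma)}.\tag{3.2}$$

The first bound and (3.1) imply

$$\sum_{l>2m}l^2|f_l|^2\lesssim\mathcal M.\tag{3.3}$$

### 3.1. The cap is controlled by its Cauchy data

**Lemma 5.** *We have*

$$k\int|\mathcal C|^2d\mu+\int_0^{2\pi}|\mathcal C(k\cos\theta,k\sin\theta)|^2d\theta+\frac1k\Big|\int_0^1y\,\overline{f'(y)}\,d(y)\,dy\Big|\lesssim\mathcal M.$$

*Proof.* Let $(\phi_l)$ be either $(e_l)$ or $(ye_l'/\eta_l)$, restricted to $(-1,1)$. We claim that

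$$\int\varpi^{\pm1}\Big|\sum c_l\hat\phi_l\Big|^2d\eta\lesssim\sum\varpi(\eta_l)^{\pm1}|c_l|^2.\tag{3.4}$$

Without the weights this follows from Plancherel. Write $N_l=N(\eta_l)$. Then

$$|\hat\phi_l(\eta)|\lesssim(1+||\eta|-\eta_l|)^{-1}\le(1+|N-N_l|)^{-1}.$$

So the weighted kernel $(\varpi(\eta)/\varpi(\eta_l))^{\pm1/2}\hat\phi_l(\eta)$ differs from the unweighted one by at most

$$C\,\frac{|(N/N_l)^{\pm1/4}-1|}{1+|N-N_l|}\lesssim\max(N,N_l)^{-3/4}\min(N,N_l)^{-1/4}.$$

This kernel defines a bounded operator, by Schur's test with test function $N^{-1/2}$. That proves (3.4).

Since $\varpi(\eta_l)\asymp\min(\omega_l,k)$, (3.3) and (3.4) give

$$\int\big(\varpi|\hat f|^2+\varpi^{-1}|\hat d|^2+k^{-2}\varpi|\widehat{yf'}|^2\big)d\eta\lesssim\mathcal M.\tag{3.5}$$

The first term of the lemma is now bounded by (2.7). The third is bounded by Plancherel and Cauchy–Schwarz.

The second term is at most $C\int_{-k}^k(\xi^{-1}|\hat d|^2+\xi|\hat f|^2)\,d\eta$, where $\xi=\sqrt{k^2-\eta^2}$. We have $\xi\lesssim\varpi$ everywhere, and $\xi\asymp\varpi$ for $|\eta|\le k-1$. So (3.5) handles everything except the $\hat d$ term on $k-1\le|\eta|\le k$. On that set $\int\xi^{-1}d\eta\lesssim k^{-1/2}$, and

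$$|\hat d(\eta)|^2\lesssim\Big(\sum|d_l|/N_l\Big)^2\lesssim\mathcal M\sum\varpi(\eta_l)N_l^{-2}\lesssim\sqrt k\,\mathcal M.\qquad\square$$

Stationary phase in Bessel's integral gives Debye's formula, uniformly for integers $|j|\le k/2$:

$$J_j(k)=\sqrt{2/\pi}\,(k^2-j^2)^{-1/4}\big(\cos(\sigma(j)-j\pi/2)+O(1/k)\big),\tag{3.6}$$

where $\sigma(x)=\sqrt{k^2-x^2}+x\arcsin(x/k)-\pi/4$. For small $\epsilon>0$, define the resonant angular momenta by

$$\Lambda=\{j\in\mathbb Z:\ |j|\le\epsilon k,\ \operatorname{dist}(\sigma(j)-j\pi/2,\ \pi/2+\pi\mathbb Z)\le\epsilon\}.$$

Let $\Pi_\Lambda$ be the corresponding Fourier projection on the circle.

**Lemma 6.** *If $\epsilon$ is a sufficiently small absolute constant and $m$ is large, then $\|\Pi_\Lambda w\|^2\le\frac34\|w\|^2$ for every $w\in L^2(\mathbb R/2\pi\mathbb Z)$ supported in a half circle.*

*Proof.* The function $\sigma$ is even, $\sigma'(x)=\arcsin(x/k)$, and $\sigma(0)=m\pi/2-\pi/4+o(1)$. Thus $\Lambda$ splits into blocks $\Lambda_s$, $s\in\mathbb Z\setminus\{0\}$, defined by

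$$\operatorname{sgn}j=\operatorname{sgn}s,\qquad|\sigma(j)-(m+|s|-1)\pi/2|\le\epsilon.$$

All elements of a block have the same parity and satisfy $|j|\asymp\sqrt{|s|k}$.

Put $D_s=\sqrt{k/|s|}$. A nonempty block has diameter $O(\epsilon D_s)$ and distance $\gtrsim D_s$ from the other blocks. Also $D_s\gtrsim1/\epsilon$, because $|j|\le\epsilon k$. Hence $\#\Lambda_s\lesssim\epsilon D_s$. The constants here do not depend on $\epsilon$.

The Montgomery–Vaughan inequality [MV] states that, for distinct reals $x_s$ and complex $z_s$,

$$\Big|\sum_{s\ne s'}\frac{z_s\bar z_{s'}}{x_s-x_{s'}}\Big|\le\frac{3\pi}2\sum_s\frac{|z_s|^2}{\min_{s'\ne s}|x_s-x_{s'}|}.$$

Given $(c_j)_{j\in\Lambda}$, choose $x_s$ uniformly and independently in each nonempty block, and put $z_s=\#\Lambda_s\,c_{x_s}$. Taking expectations gives

$$\Big|\sum_{j,j'\text{ in different blocks}}\frac{c_j\bar c_{j'}}{j-j'}\Big|\lesssim\epsilon\sum|c_j|^2.\tag{3.7}$$

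For $h=\sum_{j\in\Lambda}c_je^{ij\theta}$ we have

$$\int_0^\pi|h|^2-\int_{-\pi}^0|h|^2=2i\sum_{j\ne j'}\big(1-(-1)^{j-j'}\big)\frac{c_j\bar c_{j'}}{j-j'}.$$

Pairs in the same block contribute zero. Applying (3.7) to $c_j$ and to $(-1)^jc_j$ shows that the difference is $O(\epsilon\|h\|^2)$. By rotation invariance, every half circle therefore carries at most $3/4$ of the mass of $h$. The lemma follows by taking adjoints. $\square$

Fix such an $\epsilon\le1/4$.

**Lemma 7.** $k\|u\|^2+k^{-1}\|\psi\|_{L^2(\gamma)}^2\lesssim\mathcal M$.

*Proof.* The function $v$ is supported in a half disc. Let $v^{\rm hi}$ be its projection onto angular momenta $|j|>\epsilon k$. Let $v^{\rm nr}$ be its projection onto those $j\notin\Lambda$ with $|j|\le\epsilon k$. Lemma 6, applied on each circle, gives

$$\|v\|^2\le4\|v^{\rm hi}\|^2+4\|v^{\rm nr}\|^2.$$

By (3.1), the angular derivative $u_\theta=xu_y-yu_x$ satisfies $\|u_\theta\|^2\lesssim k\mathcal M$. Integrate by parts in the angular Fourier coefficients of $v$. The endpoint terms are values of $f$, so

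$$\|v^{\rm hi}\|^2\lesssim k^{-2}\|u_\theta\|^2+k^{-1}\|f\|^2\lesssim\mathcal M/k.$$

Write $\psi=\sum\psi_je^{ij\theta}$ on the unit circle. On $|\zeta|=\rho$, the $j$-th angular coefficient of $\widehat{\psi\,ds}$ is $2\pi(-i)^jJ_j(\rho)\psi_j$. The left side of (2.5) vanishes on $|\zeta|=k$, so Lemma 5 gives $\sum|J_j(k)\psi_j|^2\lesssim\mathcal M$. For the $j$ occurring in $v^{\rm nr}$, (3.6) gives $J_j(k)^2\gtrsim1/k$. Therefore

$$\sum_{\rm nr}|\psi_j|^2\lesssim k\mathcal M.$$

For these $j$ we have $\rho J_j(\rho)^2\lesssim1$ when $\rho\ge k/2$, and $|J_j|\le1$ everywhere. Hence $\int J_j(|\zeta|)^2d\mu\lesssim k^{-2}$. Angular projections commute with the Fourier transform and are contractions on $L^2(\mu)$. So (2.5), (2.6) and Lemma 5 give

$$\|v^{\rm nr}\|^2\lesssim k^{-2}\sum_{\rm nr}|\psi_j|^2+\int|\mathcal C|^2d\mu\lesssim\mathcal M/k.$$

This proves the bound on $u$.

Now (2.2) gives $\|u_y\|^2\lesssim k\mathcal M$. By (R4) and Lemma 5, $\int_\gamma y^2|\psi|^2\lesssim k\mathcal M$. Add (3.1) and use $x+y^2\ge1$ on $\gamma$. $\square$

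### 3.2. There is no threshold resonance

At distance $k^{-1/2}$ from the junction, reflection from the boundary acts as a quadratic phase on a half line; compare Tanner's semiclassical model [Ta]. The next lemma is a virial argument: such a phase strictly shifts the mean momentum. Write $X_+=\max(X,0)$, $Q=X_+^2/2$ and $D=-i\partial_X$.

**Lemma 8.** *Suppose $\Psi-c\mathbf 1_{X<0}\in L^2(\mathbb R)$ for some constant $c$, and $|\widehat{e^{iQ}\Psi}(p)|=|\widehat{e^{-iQ}\Psi}(p)|$ for almost every $p\ne0$. Then $\Psi=0$ on $X>0$.*

*Proof.* Write $\Psi=\Psi_0+h$, where $h\in L^2$ and $\Psi_0$ is smooth, constant for $X\le-2$, and zero for $X\ge-1$. Put $h_s=e^{isQ}h$, so that $e^{isQ}\Psi=\Psi_0+h_s$.

Fix a real $\chi\in C_c^\infty$ equal to one near zero. For $R\ge1$ define

$$A_R=\chi(D/R),\qquad\phi_R(p)=\int_0^p\chi(p'/R)^2dp',\qquad G_R=\phi_R(D)\Psi_0.$$

The functions $\phi_R(p)/p$ and their derivatives are bounded uniformly in $R$, and $\phi_R(p)/p=1$ on intervals exhausting $\mathbb R$. So $G_R\to D\Psi_0$ in Schwartz space as $R\to\infty$. In particular $\|QG_R\|\to0$. Set

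$$I(s)=\langle\phi_R(D)h_s,h_s\rangle+2\operatorname{Re}\langle G_R,h_s\rangle=\frac1{2\pi}\int\phi_R\big(|\widehat{e^{isQ}\Psi}|^2-|\hat\Psi_0|^2\big)dp.$$

By hypothesis, $I(1)=I(-1)$.

Let $K_R(X-Y)$ be the kernel of $A_R^2$. The commutator $i[\phi_R(D),Q]$ has kernel

$$K_R(X-Y)\frac{Q(X)-Q(Y)}{X-Y}=K_R(X-Y)\big(X_++O(|X-Y|)\big).$$

Since $X_+$ is Lipschitz, Schur's test gives $\|[A_R,X_+]\|=O(1/R)$ and

$$i[\phi_R(D),Q]=A_RX_+A_R+O_{L^2\to L^2}(1/R).$$

For any $h\in C_c^\infty$, differentiating the first expression for $I(s)$ therefore yields

$$\int_{-1}^1\|X_+^{1/2}A_Rh_s\|^2ds\le I(1)-I(-1)+C\|h\|^2/R+4\|QG_R\|\,\|h\|.$$

The right side is continuous in $h\in L^2$, and the left side is lower semicontinuous. So the inequality holds for our $h$. Letting $R\to\infty$ and using Fatou's lemma gives $X_+^{1/2}h=0$. $\square$

**Lemma 9.** *For large $m$, $\mathcal G\lesssim\mathcal F$.*

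*Proof.* Otherwise there is a sequence of solutions with $m\to\infty$, $E\in I_m$, $\mathcal G=\sqrt k$ and $\mathcal F=o(\sqrt k)$.

Parametrize $\gamma$ by $(x,y)=(\sin(X/\sqrt k),\cos(X/\sqrt k))$. Put $\Psi_k(X)=\psi/(\sqrt2\,k)$, extended by zero to $(0,\infty)$. By Lemma 7, $\|\psi\|\lesssim k^{3/4}$, so $\Psi_k$ is bounded in $L^2$. By (3.2), for $l=m+2j$ with $j\ge1$,

$$|f_l|\lesssim(k/l)^{3/4}j^{-7/4},\qquad k^{-1/2}\omega_l|f_l|^2\lesssim j^{-3},\qquad k^{-1/2}\omega_l|f_l|/j\lesssim j^{-9/4}.\tag{3.8}$$

Pass to a subsequence such that $\Psi_k\rightharpoonup\Psi_+$ in $L^2(0,\infty)$ and $f_{m+2j}\to c_j$ for each $j\ge0$. Put $\kappa_j=\sqrt{2\pi j}$, so that $\omega_{m+2j}/\sqrt k\to\kappa_j$ for $j\ge1$. By (3.8), $\sum|c_j|<\infty$, and dominated convergence gives

$$|c_0|^2+\sum_{j\ge1}\kappa_j|c_j|^2=1.\tag{3.9}$$

Apply (2.4) with $\xi=\sqrt k\,p$ and $\eta=\sqrt{k^2-kp^2}$, for $p$ in a compact set. Divide by $\sqrt{2k}$. We have $\eta_m-\eta\to p^2/2$, and $\eta_l^2-\eta^2=\omega_l^2+\xi^2$ for $l>m$. By (3.8), the right side converges locally uniformly to

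$$-\sin(p^2/2)\sum_{j\ge0}\frac{c_j}{\kappa_j-ip}.$$

The left side is $\int\Psi_kw_p\,dX$, where

$$w_p=e^{-ip\sqrt k\,x}\sin(\eta_m-\eta y)\longrightarrow e^{-ipX}\sin\frac{p^2+X^2}2.$$

Let $a\in C_c^\infty(\mathbb R)$. The $p$-derivatives of $\eta$ are bounded on its support, and $\sqrt k\,x\asymp X$. Integration by parts in $p$ gives $|\int a(p)w_p\,dp|\le C_a(1+X)^{-2}$. Thus $\int a(p)w_p\,dp$ converges strongly in $L^2(dX)$, and we may pass to the limit. For almost every $p$,

$$\int_0^\infty\Psi_+(X)e^{-ipX}\sin\frac{p^2+X^2}2\,dX+\sin\frac{p^2}2\sum_{j\ge0}\frac{c_j}{\kappa_j-ip}=0.\tag{3.10}$$

The integral is understood in the sense of $L^2$ Fourier transforms.

Define $\Psi=\Psi_+$ on $X>0$, and $\Psi=\sum_{j\ge0}c_je^{\kappa_jX}$ on $X<0$. Then (3.10) says that

$$e^{ip^2/2}\,\widehat{e^{iQ}\Psi}=e^{-ip^2/2}\,\widehat{e^{-iQ}\Psi}\qquad\text{for almost every }p\ne0.$$

By Lemma 8, $\Psi_+=0$. Hence $\sum_jc_j/(\kappa_j-ip)=0$ almost everywhere. This sum is meromorphic in $p$, so all its residues vanish and every $c_j$ is zero. This contradicts (3.9). $\square$

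Lemmas 7 and 9 give $\sqrt k\,|f_m|^2+k\mathcal Q\lesssim\mathcal F$. This proves positive definiteness and (i). Since $\mathcal F$ has rank $O(m)$, we get $\dim\mathcal N_E=O(m)$, and (ii) follows. Proposition 4 is proved for the stadium.

## 4. Proof of Proposition 4 for the Sinai billiard

Here $\gamma$ consists of a quarter circle and a vertical segment. On the circle $\nu_x=1-x/r$, and on the segment $\nu_x=1$. So $\nu_x$ vanishes only at $(r,1-r)$, and it does so linearly in arc length. Also $\nu_x+x^2y\nu_y\gtrsim1$ on $\gamma$. Put

$$\mathcal R=\int_\gamma(\nu_x+k^{-2})|\psi|^2ds.$$

By (R2), $\|u\|^2\lesssim\int_\gamma\nu_x|\psi|^2+\mathcal M$. By (R3) and (2.2), $\int_\gamma x^2y\nu_y|\psi|^2\lesssim k^2\|u\|^2+\mathcal M$. Together with (R1), these give

$$\mathcal R\lesssim k\mathcal F+k|f_m|^2+\sum_{l>m}\omega_l|f_l|^2.\tag{4.1}$$

On the part of $\gamma$ where $x\le r/2$, we have $\nu_x\ge1/2$, and $x$ is comparable to the square of arc length from $(0,1)$. Hence, for $\omega\gtrsim\sqrt k$,

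$$\int_\gamma\frac{e^{-2\omega x}}{\nu_x+k^{-2}}\,ds\lesssim\omega^{-1/2}+k^2e^{-\omega r}\lesssim\omega^{-1/2}.\tag{4.2}$$

By (2.3), Cauchy–Schwarz and (2.1),

$$|f_l|\lesssim\omega_l^{-5/4}\mathcal R^{1/2}\quad(l>m),\qquad\sum_{l>m}\omega_l|f_l|^2\lesssim k^{-1/2}\mathcal R.\tag{4.3}$$

Now use (2.4) with $\eta=\eta_m+\pi/2$ and $i\xi=\sqrt{\eta^2-E}\asymp\sqrt k$. Then $|s_m|\asymp1$. By (4.2) and (4.3), both the left side and the sum over $l>m$ are $O(k^{-1/8}\mathcal R^{1/2})$. Therefore

$$k|f_m|^2\lesssim k^{-1/4}\mathcal R+k^{1/2}\mathcal F.$$

Insert this and (4.3) into (4.1), and absorb the terms containing $\mathcal R$. For large $m$ we get

$$\mathcal R\lesssim k\mathcal F,\qquad|f_l|^2\lesssim k\,\omega_l^{-5/2}\mathcal F\quad(l\ge m).\tag{4.4}$$

This proves (i) and, with (R2), positive definiteness.

For (ii) we use Bessel's inequality: if a linear functional satisfies $|\ell(u)|^2\le A\,\mathcal F(u)$, then $\sum_j|\ell(u^j)|^2\le A$. Applied to each $f_l$, it gives

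$$\sum_j\|f(u^j)\|^2\lesssim\sum_{l<m}\omega_l^{-1}+k\sum_{l\ge m}\omega_l^{-5/2}\lesssim1.\tag{4.5}$$

Since $\int_\gamma(\nu_x+k^{-2})^{-1}ds\lesssim\log k$, we have $|\widehat{\psi\,ds}(\zeta)|^2\lesssim k\log k\cdot\mathcal F$ for every $\zeta$.

Next, $\sum_{l\le m}|d_l|^2\le k\mathcal F$, and (4.4) gives $|d_l|\lesssim(l-m)^{-1/8}(k\mathcal F)^{1/2}$ for $l>m$. By Hölder's inequality,

$$|\hat d(\eta)|^2\lesssim\Big(\sum_l\frac{|d_l|}{1+||\eta|-\eta_l|}\Big)^2\lesssim k\mathcal F\qquad\text{for every }\eta.$$

Finally, (2.5)–(2.7) give

$$\mathcal Q(u)\lesssim\int\big(|\widehat{\psi\,ds}|^2+|\hat d|^2\big)d\mu+\|f\|^2.$$

Sum over the $u^j$, and apply Bessel's inequality at each $\zeta$. Since $\mu(\mathbb R^2)\lesssim1/k$, (4.5) gives $\sum_j\mathcal Q(u^j)\lesssim\log k$. $\square$

## 5. Averaging over the length

From here on, the geometry enters only through Proposition 4.

### 5.1. Two auxiliary operators

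The quadratic form of $H_t$ is

$$\int_W|\nabla u|^2+\sum_l\int_{-t}^0\big(|u_l'|^2+\eta_l^2|u_l|^2\big)dx,$$

with the matching conditions $u_l(0)=f_l$. Here $f$ is the trace on $\Gamma$ from $W$. We modify this form in two steps.

- $\tilde H_t$ is obtained by replacing $(-t,0)$ with $(-\infty,0)$ in every closed channel.
- $B_t$ is obtained from $\tilde H_t$ by deleting channel $m$ and its matching condition. The resulting natural boundary condition is $d_m=0$.

Both operators have discrete spectrum below $\eta_{m+2}^2$, as one sees by dropping all matching conditions.

For $\lambda\in I_m$ outside the spectrum of $B_t$, define $U(\lambda,t)$ by applying $(B_t-\lambda)^{-1}$ to the form-bounded functional $w\mapsto\overline{f_m(w)}$. Thus $U$ is the solution with $d_m=-1$. Put $g(\lambda,t)=f_m(U)$, which is real. The resolvent identity gives

$$U(\lambda)=U(E)+(\lambda-E)(B_t-\lambda)^{-1}U(E),\qquad\partial_\lambda g=\|U\|^2.\tag{5.1}$$

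**Proposition 10.** *Let $J\subset\mathcal T$ be an interval of length $m^{-1/2}$, and let $[E-\rho,E+\rho]\subset I_m$. For all $s>0$,*

$$|\{t\in J:\|U(E,t)\|>s\}|\lesssim|J|\,\delta_m/s,\tag{5.2}$$

$$|\{t\in J:|g(E,t)|>s\}|\lesssim|J|\,\beta/s,\tag{5.3}$$

$$|\{t\in J:\operatorname{dist}(E,\operatorname{spec}B_t)\le\rho\}|\lesssim|J|\,\tau\rho.\tag{5.4}$$

The rest of this section proves the proposition.

### 5.2. The scattering matrix

For $u\in\mathcal N_E$ and $l<m$, write

$$u_l=\omega_l^{-1/2}\big(a_le^{i\omega_lx}+b_le^{-i\omega_lx}\big).$$

The definition of $\mathcal F$ and the imaginary part of (2.2) give

$$\mathcal F=2|a|^2+2|b|^2+k^{-1/2}|d_m|^2,\qquad|b|^2-|a|^2=\operatorname{Im}(d_m\bar f_m).\tag{5.5}$$

Each choice of $(a,d_m)$ determines a unique $u\in\mathcal N_E$. Uniqueness follows from (5.5) and the positive definiteness of $\mathcal F$. For existence, pose the problem on $W$ with $d_m$ prescribed and

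$$d_l+i\omega_lf_l=2i\omega_l^{1/2}a_l\quad(l<m),\qquad d_l=\omega_lf_l\quad(l>m).$$

Its form is a compact perturbation of the coercive form $\|u\|_{H^1(W)}^2+\sum_{l>m}\omega_l|f_l|^2$, so the Fredholm alternative applies.

Let $Pa$ be the solution with data $(a,0)$. Its outgoing vector is $b=\mathsf Sa$, and $\mathsf S$ is unitary by (5.5). Also $\mathcal F(Pa)=4|a|^2$.

Let $u^0$ be the solution with data $(0,-1)$. Write its outgoing vector as $\mathsf Sa^0$, and put $g_0=f_m(u^0)$. By (5.5), $|a^0|^2=\operatorname{Im}g_0$. Proposition 4(i) then gives $|g_0|^2\lesssim\beta(|g_0|+\beta)$. Hence

$$|g_0|+|a^0|^2+\mathcal F(u^0)\lesssim\beta,\qquad|f_m(Pa)|\lesssim\sqrt\beta\,|a|.\tag{5.6}$$

For $t\in\mathcal T$, the squared norm of $u$ in the Hilbert space of $B_t$ is at most

$$\|u\|_*^2:=\mathcal Q(u)+2t_+\sum_{l<m}\omega_l^{-1}\big(|a_l|^2+|b_l|^2\big).$$

By Proposition 4(ii), (2.1) and Bessel's inequality, this form has trace $O(\tau)$ relative to $\mathcal F$. So there is a matrix $T$, independent of $t$, such that

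$$\|Pa\|_*=|Ta|,\qquad\|T\|_{\rm HS}^2\lesssim\tau,\qquad\|u^0\|_*^2\lesssim\beta\tau.\tag{5.7}$$

Put $K=\operatorname{diag}(\omega_l)_{l<m}$. The boundary condition at $x=-t$ in the open channels reads $a=\pm e^{2itK}b$, with the minus sign for Dirichlet. Define

$$V(t)=\pm e^{2itK}\mathsf S,\qquad M(t)=(1-V(t))^{-1}.$$

The $E$-eigenspace of $B_t$ is $P\ker(1-V(t))$. When it is trivial,

$$U(E,t)=u^0+P(M(t)-1)a^0.\tag{5.8}$$

For $\operatorname{Im}t>0$, (2.1) gives $\|V(t)\|\le e^{-c\sqrt m\operatorname{Im}t}$. So $M$ is meromorphic on $\mathbb C$. In the upper half-plane it is holomorphic and has nonnegative real part. If $t_0$ is the midpoint of $J$, then

$$\|M(t_0+i|J|)\|\lesssim1.\tag{5.9}$$

### 5.3. Proof of (5.2) and (5.3)

For a vector $w$, put $F(t)=\langle M(t)w,w\rangle$. The harmonic function $\operatorname{Re}\frac F{F+s}$ takes values in $[0,1]$ and is at most $|F|/s$. It is at least $1/2$ wherever $|F|\ge s$. The Poisson formula at $t_0+i|J|$ and (5.9) give

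$$|\{t\in J:|F(t)|\ge s\}|\lesssim|J|\,|w|^2/s.$$

By polarization and scaling,

$$|\{t\in J:|\langle M(t)a^0,w\rangle|\ge s\}|\lesssim|J|\,|a^0|\,|w|/s.\tag{5.10}$$

Let $z$ be a standard complex Gaussian vector. For any fixed vector $w$, the event $|\langle w,z\rangle|\ge|w|$ has probability at least $1/e$. Also $\mathbb E|T^*z|\le\|T\|_{\rm HS}$. Applying (5.10) with $T^*z$ in place of $w$ and taking expectations gives

$$|\{t\in J:|TM(t)a^0|\ge s\}|\lesssim|J|\,|a^0|\,\|T\|_{\rm HS}/s.\tag{5.11}$$

By (5.6)–(5.8),

$$\|U\|\le C\delta_m+|TMa^0|,\qquad|g|\le C\beta+|\langle Ma^0,w\rangle|,$$

for a fixed vector $w$ with $|w|\lesssim\sqrt\beta$. Estimates (5.2) and (5.3) are trivial for $s\le2C\delta_m$ and $s\le2C\beta$, respectively. For larger $s$ they follow from (5.11) and (5.10).

### 5.4. Proof of (5.4)

Rescale the open channels to a fixed interval. The form and the inner product of $B_t$ then depend analytically on $t$, on a fixed domain. By analytic perturbation theory [Ka, Chapter VII], the eigenvalues in $I_m$ lie on analytic branches $\mu_j(t)$ with orthonormal analytic eigenfunctions $u^j$.

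Suppose some branches pass through $E$ at $t=t_*$. Their eigenfunctions there are $u^j=Pa^j$, and the $a^j$ form a basis of $\ker(1-V(t_*))$. Differentiating the weak eigenvalue equation gives

$$-\mu_j'\,\delta_{jj'}=\frac1{t_*}\sum_{l<m}\int_{-t_*}^0\Big((u^j_l)'\,\overline{(u^{j'}_l)'}+\omega_l^2\,u^j_l\,\overline{u^{j'}_l}\Big)dx=4\langle Ka^j,a^{j'}\rangle.\tag{5.12}$$

In particular, $\mu_j'<0$.

Let $\Pi$ be the orthogonal projection onto $\ker(1-V(t_*))$. Since $V(t_*)$ is unitary and $V'=2iKV$, the Schur complement formula gives

$$M(t)=\frac i{2(t-t_*)}(\Pi K\Pi)^{-1}\Pi+O(1),$$

with the inverse taken on the range of $\Pi$. By (5.12),

$$(\Pi K\Pi)^{-1}\Pi=\sum_j\frac4{|\mu_j'|}\langle\,\cdot\,,a^j\rangle a^j.$$

Now put $F(t)=\operatorname{tr}(TM(t)T^*)$. It has nonnegative real part in the upper half-plane. Its polar part at $t_*$ is $ic_*/(t-t_*)$, where

$$c_*=2\sum_j\frac{|Ta^j|^2}{|\mu_j'|}\ge2\sum_j\frac1{|\mu_j'|},$$

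because $|Ta^j|\ge\|u^j\|=1$. Each such pole is an atom in the Herglotz representation of $F$. Therefore

$$\frac1{2|J|}\sum_{t_*\in J}c_*\le\operatorname{Re}F(t_0+i|J|)\lesssim\tau,$$

by (5.7) and (5.9).

Thus, at every energy in $I_m$, the sum of $1/|\mu_j'|$ over all crossings in $J$ is $O(\tau|J|)$. Changing variables from $t$ to the energy on each branch gives

$$\int_J\#\big(\operatorname{spec}B_t\cap[E-\rho,E+\rho]\big)\,dt\lesssim\tau\rho|J|.$$

This proves (5.4). $\square$

## 6. Proofs of the theorems

### Proof of Theorem 3

Put $\alpha=n\delta_m/\varepsilon$ and $\rho=\alpha/\tau$, so that $\alpha\rho=n^2\beta/\varepsilon^2$. We may assume that $\alpha$ is smaller than a fixed constant, since otherwise the exceptional set may be all of $\mathcal T$. Then $n\le m^{1/4}$, and $E_{m,n}(t)+[-1,1]\subset I_m$. Also $\varepsilon,\rho\ge1/m$.

**Step 1: the good lengths.** Cover $\mathcal T$ by intervals $J\subset\mathcal T$ of length $m^{-1/2}$, with total length at most $2|\mathcal T|$. Fix one of them and put $E=E_{m,n}(t_0)$. For $t\in J$,

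$$|E_{m,n}(t)-E|\le Cn^2\beta\le C\alpha\rho\le\rho/8.$$

Let $c>0$ be a small constant. By Proposition 10, all $t\in J$ outside a set of measure $O(\alpha|J|/c)$ satisfy

$$\operatorname{dist}(E,\operatorname{spec}B_t)>\rho,\qquad\|U(E)\|\le c\varepsilon/n,\qquad|g(E)|\le c\varepsilon^2\rho/n^2.$$

Fix such a $t$. By (5.1), on $|\lambda-E|\le\rho/2$ the function $g$ is increasing, and

$$\|U(\lambda)\|\le2c\varepsilon/n,\qquad|g(\lambda)|\le2c\varepsilon^2\rho/n^2.\tag{6.1}$$

**Step 2: an eigenfunction of $\tilde H_t$.** For $\lambda$ in this window, put

$$p_n=\frac{n\pi}{2t},\qquad p=\sqrt{\lambda-\eta_m^2},\qquad\vartheta=(p-p_n)t=O\big(|\lambda-E_{m,n}(t)|/n\big).$$

In channel $m$, the solutions satisfying the boundary condition at $x=-t$ are the multiples of $h(x)=-\sin(px+\vartheta)$. We have $h(0)=-\sin\vartheta$ and $h'(0)=-p\cos\vartheta$.

Since $\lambda\notin\operatorname{spec}B_t$, any $\lambda$-eigenfunction of $\tilde H_t$ is a multiple of

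$$h\oplus p\cos\vartheta\;U(\lambda).\tag{6.2}$$

This function is an eigenfunction exactly when $h(0)=f_m$, that is, when

$$p^{-1}\tan\vartheta+g(\lambda)=0.$$

The first term vanishes at $E_{m,n}(t)$. Since $\vartheta$ is small, its derivative in $\lambda$ is positive and comparable to $n^{-2}$ throughout the window. By (6.1), there is exactly one root $\tilde\lambda$ in the window, and

$$|\tilde\lambda-E_{m,n}(t)|\le Cc\varepsilon^2\rho\le\varepsilon^2\rho/16.$$

At this root, (6.2) differs from $-\sin(p_nx)e_m(y)\mathbf 1_{-t<x<0}$ by $O(c\varepsilon)$ in $L^2$. Choose $c$ small. Then the normalized eigenfunction $\tilde\varphi$, with a suitable sign, is within $\varepsilon/2$ of the normalized restriction of $q_{m,n}$ to $\Omega_t$.

**Step 3: return to $H_t$.** Take a normalized eigenfunction of $H_t$ or $\tilde H_t$ with eigenvalue in $I_m$. Each closed component is a multiple of $e^{\omega_lx}$, $\sinh\omega_l(x+t)$ or $\cosh\omega_l(x+t)$, with $\omega_l\gtrsim\sqrt m$. So the closed components and their $x$-derivatives have total $L^2$ norm $O(e^{-c'\sqrt m})$ on $x<-t_-/2$.

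Multiply the closed components by a smooth cutoff equal to one for $x>-t_-/2$ and zero for $x<-3t_-/4$. This changes the function by $O(e^{-c'\sqrt m})$, and produces an $O(e^{-c'\sqrt m})$ quasimode of the other operator.

Applying this to $\tilde\varphi$ shows that $H_t$ has an eigenvalue exponentially close to $\tilde\lambda$. Conversely, by the spectral theorem, every eigenfunction of $H_t$ with eigenvalue in $[E-3\rho/8,E+3\rho/8]$ is exponentially close to a multiple of $\tilde\varphi$. So this interval contains exactly one eigenvalue of $H_t$, counted with multiplicity.

Since $\varepsilon,\rho\ge1/m$, the exponential errors are negligible. The eigenvalue is within $\varepsilon^2\rho\le\varepsilon n\delta_m$ of $E_{m,n}(t)$. It is at distance at least $\rho/8$ from the other eigenvalues. Reflecting the eigenfunction to the full billiard and summing the exceptional measures over $J$ proves Theorem 3. $\square$

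### Proof of Theorems 1 and 2, parts (a) and (b)

It suffices to treat $t\in\mathcal T$. Apply Theorem 3 with $\varepsilon=n\delta_m\log^2m$, which is at most one for the pairs in question when $m$ is large. The exceptional set for each pair has measure $O(\log^{-2}m)$.

Among the pairs in question with $2^j\le m<2^{j+1}$, let $\pi_j(t)$ be the proportion for which $t$ is exceptional. Then $\int_{\mathcal T}\pi_j\,dt\lesssim j^{-2}$. Hence $\sum_j\pi_j(t)<\infty$, and so $\pi_j(t)\to0$, for almost every $t$. This proves both density statements.

The number of pairs in (b) is comparable to $M/(\delta_M\log^3M)$, and their eigenvalues are $O(M^2)$. For large $m$, different pairs give orthogonal eigenfunctions. Indeed, the $q_{m,n}$ are orthonormal, the errors are at most $1/\log m$, and each eigenvalue is simple in its symmetry class. Taking $M\asymp\sqrt E$ gives the stated counts. $\square$

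### Proof of Theorems 1 and 2, part (c)

Apply Theorem 3 with $\varepsilon=1/\log m$ to all $n\le\log m$. Let $G_m\subset\mathcal T$ be the set of lengths that are exceptional for none of these $n$. Then

$$|\mathcal T\setminus G_m|\lesssim\delta_m\log^3m,$$

and for $t\in G_m$ the spectral gaps are at least $\delta_m/8$. Put $r_m=\delta_m/(m^2\log m)$.

Suppose $t\in G_m$, $t'\in\mathcal T$ and $|t'-t|<r_m$. Identify $L^2(\Omega_{t'})$ unitarily with $L^2(\Omega_t)$ by a smooth stretching of $x$ inside the rectangle. The two quadratic forms differ by $O(r_m\|u\|_{H^1}^2)$. Therefore

$$\|(H_t+m^2)^{-1}-(H_{t'}+m^2)^{-1}\|\lesssim r_mm^{-2}.$$

The relevant eigenvalue of the first resolvent is isolated by a gap $\gtrsim\delta_mm^{-4}$. So the eigenfunction moves by $O(r_mm^2/\delta_m)=O(1/\log m)$, and the eigenvalue of $H_t$ moves by $O(m^2r_m)=o(1)$. The changes in $q_{m,n}$ and $E_{m,n}$ are also $o(1)$.

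Hence the conclusion of (c) holds whenever $\operatorname{dist}(t,G_m)<r_m$ for infinitely many $m$. The remaining lengths lie in

$$\bigcup_M\bigcap_{m\ge M}Z_m,\qquad Z_m=\{t\in\mathcal T:\operatorname{dist}(t,G_m)\ge r_m\}.$$

Take a maximal $r_m$-separated subset of $Z_m$. The open intervals of radius $r_m/2$ around its points are disjoint and avoid $G_m$. So it has

$$O(\delta_m\log^3m/r_m)=O(m^2\log^4m)$$

points, and $Z_m$ is covered by that many intervals of radius $r_m$.

The ratio of consecutive $r_m$ tends to one. Each set $\bigcap_{m\ge M}Z_m$ therefore has upper box dimension at most

$$\lim_{m\to\infty}\frac{2\log m}{\log(1/r_m)}.$$

This limit is $8/9$ for the stadium and $16/17$ for the Sinai billiard. A set of upper box dimension less than one is nowhere dense. So the countable union is meagre and has the stated packing dimension. $\square$
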